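# $\aleph_\omega$ can be Jónsson, Rowbottom or Magidor

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an extendible cardinal with a supercompact cardinal above it, we force that GCH holds and $\aleph_\omega$ is a Rowbottom cardinal, and hence a Jónsson cardinal. A variant of the construction makes $\aleph_\omega$ a Magidor cardinal. The same hypothesis implies outright that Magidor cardinals exist. They were previously obtained only from rank-into-rank embeddings.

## 1. Introduction

For a cardinal $\lambda$ and $A\subseteq\lambda$, let $[A]^{<\chi}_{\rm bd}$ be the family of subsets of $A$ that have size $<\chi$ and are bounded in $\lambda$.

The cardinal $\lambda$ is *Jónsson* if for every $f:[\lambda]^{<\omega}\to\lambda$ there is $A\in[\lambda]^\lambda$ with $f''[A]^{<\omega}\ne\lambda$. It is *Magidor* if the same holds for colorings of the bounded countably infinite subsets of $\lambda$. Magidor cardinals are Jónsson [GH]. We also use the following relation.

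> $\mathrm{Row}(\lambda,\chi,\eta)$: for all $\mu<\lambda$ and $f:[\lambda]^{<\chi}_{\rm bd}\to\mu$, there is $A\in[\lambda]^\lambda$ with $|f''[A]^{<\chi}_{\rm bd}|\le\eta$.

A cardinal $\lambda>\omega_1$ is *Rowbottom* if $\mathrm{Row}(\lambda,\omega,\omega)$ holds. If $\eta^+<\lambda$, then $\mathrm{Row}(\lambda,\omega,\eta)$ implies that $\lambda$ is Jónsson, and $\mathrm{Row}(\lambda,\omega_1,\eta)$ implies that $\lambda$ is Magidor. To see this, apply the relation to $x\mapsto\min(f(x),\eta^+)$.

### Previous results

No $\aleph_n$ is Jónsson [EH]. Whether $\aleph_\omega$ can be Jónsson is a longstanding open problem; see [Ka, §8] and [E]. The closest results known to me are these.

- Prikry [P] showed that a limit of $\omega$ measurable cardinals is Rowbottom.
- Silver showed that if $\aleph_\omega$ is Jónsson and $2^{\aleph_0}<\aleph_\omega$, then a Chang conjecture for an infinite sequence of $\aleph_n$'s holds (see [E]). Making $\aleph_\omega$ Jónsson requires inner models with measurable cardinals [Ko].
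- Foreman [F] forced $(\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_2,\aleph_1,\aleph_0)$ from a 2-huge cardinal. From a huge cardinal, Eskew and Hayut [EsH] forced $(\aleph_{n+1},\aleph_n)\twoheadrightarrow(\aleph_{m+1},\aleph_m)$ for all $m<n<\omega$.
- Without the axiom of choice, $\aleph_\omega$ can be Rowbottom (Apter [A], Apter and Koepke [AK]). Under AD it has the Magidor property for sets of order type $\omega$ (Ben-Neria and Garti [BG]).

In ZFC, Magidor cardinals were known to follow from the rank-into-rank axioms I1 (Magidor) and I2 (Shioya); see [GH]. Garti, Hayut and Shelah [GHS] call their consistency strength "a primary question". They leave open whether the first Magidor cardinal must lie below I2.

### New results

**Theorem A.** *If ZFC is consistent with an extendible cardinal and a supercompact cardinal above it, then each of the following theories is consistent.*

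1. *ZFC + GCH + "$\aleph_\omega$ is Rowbottom".*
2. *ZFC + GCH + "$\aleph_\omega$ is Magidor".*

*In both cases $\aleph_\omega$ is Jónsson.*

This follows from the cases $\chi=\omega$ and $\chi=\omega_1$ of the next theorem.

**Theorem B.** *Let $\rho$ be extendible, $\delta>\rho$ supercompact, and $\chi<\rho$ an infinite regular cardinal. There is a set-generic extension, with no new sequences of ordinals of length $<\chi$, in which $\mathrm{Row}(\chi^{+\omega},\chi,\chi)$ holds and GCH holds on $[\chi,\chi^{+\omega})$.*

**Theorem C.** *If $\rho$ is extendible and $\delta>\rho$ is supercompact, then there is a Magidor cardinal between $\rho$ and $\delta$.*

If $\kappa$ is almost huge, then $V_\kappa$ has a proper class of extendible cardinals, and extendible cardinals are supercompact [Ka, §§23–24]. So by Theorem C every almost huge cardinal is a limit of Magidor cardinals. In particular, the first Magidor cardinal lies below the critical point of any I2 embedding.

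### Method

We cut a sequence of inaccessible cardinals into consecutive finite blocks. Each new block is the image, under an elementary embedding, of the concatenation of all earlier ones. The range of the embedding generates a model $Z_n$ that is large on the new block and very small below it. We arrange that the small part of $Z_{n+1}$ is contained in $Z_n$. This lets us glue the large parts together (§2).

We then collapse all but countably many cardinals in the interval. To build a master condition for $Z_n$, the forcing on the earlier blocks must supply a generic filter for the trace on $Z_n$ of a term forcing for the new block. The main new device is an idempotent operator $\mathbb T_\rho$ on definable posets, which makes this possible at all stages at once (§§3–6).

Several ingredients come from earlier work.

- Term forcing is due to Laver, and master conditions to Silver; see [C].
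- Anticipating collapses computed in other models goes back to Kunen [Ku].
- Adjoining a point to the range of an embedding to obtain Chang-type models follows Hayut [H] and [EsH].
- The reflection argument in Proposition 2.2 is modelled on Woodin's end-extension argument for the stationary tower [L].
- Gluing along blocks is in the spirit of Prikry's theorem.

## 2. Coherent hulls

Let $\theta$ be inaccessible, let $\pi:V_\theta\to V_{\theta'}$ be elementary with critical point $\rho$, and let $b\in V_{\pi(\rho)}$. Put
$$Z(\pi,b)=\{\pi(F)(b): F\in V_\theta\text{ is a function with domain }V_\rho\}.$$

**Lemma 2.1.** *Let $Z=Z(\pi,b)$.*

(a) $\operatorname{ran}\pi\cup\{b\}\subseteq Z\prec V_{\theta'}$.

(b) *If $y\in V_\theta$ is nonempty, then $Z\cap\pi(y)=\{\pi(F)(b): F:V_\rho\to y\}$.*

(c) *If $x\in Z$ and $|x|\le\pi(\rho)$, then $|Z\cap x|\le2^\rho$. In particular $|Z\cap V_{\pi(\rho)}|\le 2^\rho$.*

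(d) *If $\rho\in Z$, then $Z$ is closed under $\rho$-sequences.*

*Proof.* (a) Constant functions and the identity give the inclusion. Suppose $V_{\theta'}\models\exists y\,\varphi(y,\pi(F_1)(b),\dots,\pi(F_l)(b))$. Choose $F$ so that $F(x)$ witnesses $V_\theta\models\exists y\,\varphi(y,F_1(x),\dots,F_l(x))$ whenever a witness exists. Then $F\in V_\theta$, and $\pi(F)(b)$ is a witness in $Z$.

(b) Replace each value of $F$ outside $y$ by a fixed element of $y$.

(c) By (b), $|Z\cap\pi(\rho)|\le2^\rho$. Now use an injection $x\to\pi(\rho)$ belonging to $Z$.

(d) Given $F_\xi$ for $\xi<\rho$, let $F(x)=\langle F_\xi(x):\xi<\rho\rangle$. Then $\langle\pi(F_\xi)(b):\xi<\rho\rangle=\pi(F)(b)\restriction\rho\in Z$. ∎

A *block* is a finite increasing sequence $s$ of inaccessible cardinals whose length is one of $1,2,4,8,\dots$. Let $\theta(s)$ be the least inaccessible above $\max s$, and let $H_s=V_{\theta(s)}$.

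Suppose $s,t$ are blocks of equal length with $\theta(s)<\min t$. An *$(s,t)$-hull* is a set $Z=Z(\pi,b)$ such that:

- $\pi:H_s\to H_t$ is elementary, has critical point $\min s$, and $\pi(s)=t$;
- $b\in V_{\min t}$ and $s\in Z$.

**Proposition 2.2.** *Let $\rho$ be extendible and $\delta>\rho$ supercompact. There are blocks $s_n,t_n\in V_\delta$, with $s_0=\langle\rho\rangle$ and $s_{n+1}=s_n{}^\frown t_n$, that have the following property. For any choice of $x_n\in H_{t_n}$ $(n<\omega)$, there are $(s_n,t_n)$-hulls $Z_n$ such that for all $n$,*
$$x_n\in Z_n\qquad\text{and}\qquad Z_{n+1}\cap H_{s_{n+1}}\subseteq Z_n. \tag{1}$$

Note that $H_{s_{n+1}}=H_{t_n}$.

*Proof.* By extendibility, fix an elementary $j:V_\delta\to V_{\delta'}$ with critical point $\rho$ and $j(\rho)>\delta$. For $b\in V_\delta$ write $Y(b)=Z(j,b)$.

**Claim.** For every block $s\in V_\delta$ with $\min s=\rho$, there is a block $t\in V_\delta$ with the following property. Whenever $b\in V_\delta$ and $s,t\in Y(b)$, there is an $(s,t)$-hull $Z$ with
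$$Z\cap H_s\ \subseteq\ Y(b)\cap H_t\ \subseteq\ Z.$$

We use Magidor's characterization of supercompactness [M]. If $\gamma<\delta<\alpha$ and $x\in V_\alpha$, then there are $\bar\alpha<\delta$ and an elementary $k:V_{\bar\alpha}\to V_\alpha$ with critical point above $\gamma$ and $x\in\operatorname{ran}k$. (Reflect the restriction to $V_\alpha$ of a $|V_\alpha|$-supercompactness embedding.)

Let $t^*=j(s)$. Apply the characterization with $\gamma=\theta(s)$, $\alpha=\theta(t^*)+\omega$ and $x=t^*$. We obtain a block $t\in V_\delta$ with $\theta(s)<\min t$ and an elementary map
$$k:V_{\theta(t)+\omega}\to V_{\theta(t^*)+\omega},\qquad k(t)=t^*,\qquad \operatorname{crit}k>\theta(s). \tag{2}$$

Suppose $s,t\in Y(b)$. We also have $t^*\in Y(b)\prec V_{\delta'}$, so we may take the map $k$ in (2) to be an element of $Y(b)$. Put
$$w=Y(b)\cap H_t,\qquad Z^*=Y(b)\cap H_{t^*}.$$
By Lemma 2.1(b), $Z^*=Z(j\restriction H_s,b)$, so $Z^*$ is an $(s,t^*)$-hull.

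By Lemma 2.1(c), $|w|\le2^\rho<\operatorname{crit}k$. Hence $k(w)=k''w$. This set is contained in $Z^*$, because $k\in Y(b)$ and $w\subseteq Y(b)$. Also $Z^*\cap H_s\subseteq w$, and $k$ fixes $H_s$ pointwise. Thus
$$Z^*\cap H_s\subseteq k(w)\subseteq Z^*.$$
So $V_{\theta(t^*)+\omega}$ satisfies "there is an $(s,t^*)$-hull $Z$ with $Z\cap H_s\subseteq k(w)\subseteq Z$". By elementarity of $k$, there is an $(s,t)$-hull $Z$ with $Z\cap H_s\subseteq w\subseteq Z$. This proves the Claim.

Define $t_n$ by applying the Claim to $s_n$. Given the $x_n$, let $b\in V_\delta$ be an $\omega$-sequence listing all the $s_n$, $t_n$ and $x_n$. All of them belong to $Y(b)$. Take $Z_n$ from the Claim. Then $x_n\in Z_n$, and
$$Z_{n+1}\cap H_{s_{n+1}}\subseteq Y(b)\cap H_{t_n}\subseteq Z_n.\qquad∎$$

Fix such blocks, and write
$$\nu_n=\max s_n,\qquad \lambda=\sup_n\nu_n<\delta,\qquad X_n=[\nu_n]^{\le\rho}.$$
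Given hulls $Z_n$ as in (1), put
$$A_n=Z_n\cap[\nu_n,\nu_{n+1}).$$
If $\pi_n$ is the embedding defining $Z_n$, then $A_n\supseteq\pi_n''[\rho,\nu_n)$. So $\bigcup_{n\ge N}A_n$ has order type $\lambda$ for every $N$.

For a function $h$ on $X_{n+1}$ and $c\in[A_n]^{\le\rho}$, define $h_c$ on $X_n$ by $h_c(x)=h(x\cup c)$. We will use the next lemma both in $V$ and in a generic extension.

**Lemma 2.3 (gluing).** *Let $f$ be a function on $\bigcup_nX_n$. For $n\ge N$, let $\mathcal F_n$ be a family of functions on $X_n$. Suppose that for all $n\ge N$,*
$$h\in\mathcal F_{n+1}\cup\{f\restriction X_{n+1}\}\ \text{ and }\ c\in[A_n]^{\le\rho}\quad\Longrightarrow\quad h_c\in\mathcal F_n. \tag{3}$$
*Then $f$ takes at most $|\mathcal F_N|$ values on the bounded subsets of $\bigcup_{n\ge N}A_n$ of size $\le\rho$.*

*Proof.* Write such a set as $a=c_N\cup\dots\cup c_n$ with $c_l\subseteq A_l$. Start with $f\restriction X_{n+1}$ and apply (3) successively with $c_n,c_{n-1},\dots,c_N$. The result is some $h\in\mathcal F_N$ with $h(\emptyset)=f(a)$. ∎

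*Proof of Theorem C.* Let $f:\bigcup_nX_n\to\mu$ with $\mu<\lambda$, and choose $N$ with $\mu\le\nu_N$. Take hulls as in (1), with $f\restriction X_{n+1}\in Z_n$ for $n\geq N$.

For $n\ge N$, let $\mathcal F_n$ be the set of functions $X_n\to\mu$ belonging to $Z_n$. Then $\mathcal F_n\subseteq Z_n\cap H_{s_n}$, so $|\mathcal F_n|\le2^\rho$.

For $h,c$ as in (3), we have $h\in Z_n$ by (1) and $c\in Z_n$ by Lemma 2.1(d). Hence $h_c\in\mathcal F_n$. Lemma 2.3 now gives $\mathrm{Row}(\lambda,\rho^+,2^\rho)$, so $\lambda$ is Magidor. ∎

## 3. Term forcing and the operator $\mathbb T_\rho$

### Conventions

Posets have a greatest element $1$, and $q\le p$ means that $q$ is stronger. We identify a preorder with its quotient by the equivalence $p\le q\le p$. The symbol $\cong$ means isomorphism of these quotients. All products have full support.

A *cone* of $P$ is a set $P\restriction p=\{q:q\le p\}$. The terms "$\mu$-closed" and "$\mu$-directed closed" refer to families of size $<\mu$. We take $\mathrm{Col}(\mu,\kappa)$ to be the tree ${}^{<\mu}\kappa$. For regular $\mu$ it is $\mu$-directed closed and isomorphic to each of its cones.

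An order-preserving map $e:P\to Q$ is *open* if whenever $q\le e(p)$ there is $p'\le p$ with $e(p')\le q$. A *projection* is an open map with $e(1)=1$. We write $P\rhd Q$ if a projection $P\to Q$ exists. Compositions and products of projections are projections.

Under a projection $e$, a $P$-generic filter induces a $Q$-generic filter. If $p$ forces a statement about the induced extension, then $e(p)$ forces that statement in $Q$.

The next two lemmas are standard.

**Lemma 3.1 (Easton).** *Let $\nu$ be an infinite cardinal, let $|P|,|X|\le\nu$, and let $R$ be $\nu^+$-closed. Let $\dot h$ be a $P\times R$-name for a function from $X$ to the ordinals. Then for densely many $r\in R$ there is a $P$-name $\dot h'$ with $(1,r)\Vdash\dot h=\dot h'$.*

*Proof.* Run through the pairs $(p,x)\in P\times X$, building a decreasing sequence in $R$. At the step for $(p,x)$, extend the current condition to some $r'$ such that $(p',r')$ decides $\dot h(x)$ for some $p'\le p$. Let $r$ be a lower bound of the sequence. For each $x$, densely many $p'$ are such that $(p',r)$ decides $\dot h(x)$. These decisions define $\dot h'$. ∎

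**Lemma 3.2.** *If $\mu$ is regular, $R$ is $\mu$-closed and $|R|\le\kappa$, then $\mathrm{Col}(\mu,\kappa)\rhd R$.*

*Proof.* Define $e$ by recursion on the tree. Set $e(\emptyset)=1$. Let $\langle e(p^\frown\alpha):\alpha<\kappa\rangle$ enumerate $R\restriction e(p)$. At a node of limit length, choose a lower bound of the values at its predecessors. ∎

### Term forcing

Let $\dot Q$ be a $B$-name for a poset. The *term forcing* $T(B,\dot Q)$ consists of the names $\tau$ with $\Vdash\tau\in\dot Q$, ordered by $\tau'\le\tau$ iff $\Vdash\tau'\le\tau$. Formally, each equivalence class is represented by the set of its members of least rank, so the definition involves no choices.

We take $B*\dot Q$ to be $B\times T(B,\dot Q)$ with the usual iteration preorder. The following facts are routine consequences of mixing names and the maximum principle; see [C].

- **(T1)** Suppose $\mu>|B|$ is regular and $\dot Q$ is forced to be $\mu$-closed, or $\mu$-directed closed. Then $T(B,\dot Q)$ has the same property. If $\kappa>|B|$ is inaccessible and $\Vdash|\dot Q|\le\kappa$, then $|T(B,\dot Q)|\le\kappa$.
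- **(T2)** For an index set $I\in V$, $T(B,\prod_{i\in I}\dot Q_i)\cong\prod_{i\in I}T(B,\dot Q_i)$. The first product is computed in the extension.
- **(T3)** A name for a projection or isomorphism $\dot Q\to\dot R$ induces a map of the same kind $T(B,\dot Q)\to T(B,\dot R)$.
- **(T4)** $T(B,\dot T(\dot C,\dot Q))\cong T(B*\dot C,\dot Q)$, by identifying $B$-names for $\dot C$-names with $B*\dot C$-names.
- **(T5)** The identity is a projection $B\times T(B,\dot Q)\to B*\dot Q$.

A *definable poset* $\Phi$ is a definition of a poset from ordinal parameters. We write $\dot\Phi$ for a name for the poset that this definition yields **in the generic extension**. The definition does not refer to the generic filter. Therefore
$$B\cong B'\quad\Longrightarrow\quad T(B,\dot\Phi)\cong T(B',\dot\Phi)\ \text{ and }\ B*\dot\Phi\cong B'*\dot\Phi. \tag{4}$$

In the rest of this section, $\rho$ is any inaccessible cardinal. Let $I_\rho$ be the set of pairs $(B,\xi)$ with $B\in V_\rho$ a poset and $\xi<\rho$. Thus $I_\rho\subseteq V_\rho$ and $|I_\rho|=\rho$.

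Suppose $\Phi$ defines a poset in every extension by forcing of size $<\rho$. Define
$$\mathbb T_\rho\Phi=\prod_{(B,\xi)\in I_\rho}T(B,\dot\Phi).$$
This is again a definable poset, meaningful in every such extension. Taking $B$ trivial shows that $\mathbb T_\rho\Phi\rhd\Phi$.

**Lemma 3.3.** *Let $\Psi$ be the definable poset $\mathbb T_\rho\Phi$.*

(a) *$\Psi$ is isomorphic to the product of $\rho$ copies of itself.*

(b) *$\Psi\rhd T(B,\dot\Psi)$ for every poset $B$ of size $<\rho$.*

(c) $\mathbb T_\rho\Psi\cong\Psi$.

*Proof.* Call a poset *basic* if it is isomorphic to $T(C,\dot\Phi)$ for some $C$ of size $<\rho$. By (4), $\Psi$ is a product of $\rho$ basic posets in which each basic isomorphism type occurs exactly $\rho$ times. This description determines $\Psi$ up to isomorphism, which gives (a).

Let $|B|<\rho$. Take a $B$-name for a bijection from $\rho$ onto the set $I_\rho$ of the extension. Let $\dot C_\zeta$ name the first coordinate of its value at $\zeta$. By (T2)–(T4),
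$$T(B,\dot\Psi)\cong\prod_{\zeta<\rho}T(B*\dot C_\zeta,\dot\Phi).$$
Since $\rho$ is inaccessible, $|B*\dot C_\zeta|<\rho$. So $T(B,\dot\Psi)$ is a product of $\rho$ basic posets. It is therefore isomorphic to a subproduct of $\Psi$, which gives (b).

It follows that $\mathbb T_\rho\Psi$ is also a product of $\rho$ basic posets. It has $\Psi$ as a factor, so each type occurs exactly $\rho$ times. This gives (c). ∎

## 4. The poset attached to a block

We define a definable poset $\mathbb P(s)$ for each block $s$, by recursion on its length. If $s$ has length $1$, then $\mathbb P(s)$ is trivial. If $s^\frown t$ is a block and $s,t$ have equal length, put
$$\mathbb Q(s,t)=\mathrm{Col}\big((\max s)^+,\min t\big)\times\mathbb P(t),$$
$$\mathbb P(s^\frown t)=\mathbb T_{\min s}\big(\mathbb P(s)*\dot{\mathbb Q}(s,t)\big).$$
Here $\alpha^+$ is the least cardinal above the ordinal $\alpha$. In the factor indexed by $(B,\xi)$, the poset $\mathbb P(s)$ is computed in $V^B$. The poset $\mathbb Q(s,t)$ is computed after further forcing with that $\mathbb P(s)$.

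By Lemma 4.1(a) below, $|\mathbb P(s)|\le\max s$. So in these extensions $t$ remains a block and $(\max s)^+$ is unchanged.

*Formalization.* For each $n$, the recursion produces a formula defining $\mathbb P(s)$ for blocks of length $2^n$. Products, term forcings and iterations of posets in $V_\theta$ are computed correctly in $V_\theta$ when $\theta$ is inaccessible. So, by induction, the definition is absolute to $V_\theta$ for every inaccessible $\theta>\max s$. To treat all $n$ simultaneously, interpret the formulas in the set model $V_\delta$ and its set-generic extensions. The inductions below are carried out in all these models at once.

**Lemma 4.1.** *Let $u=\langle\kappa_0,\dots,\kappa_r\rangle$ be a block.*

(a) *$\mathbb P(u)$ is $\kappa_0^+$-directed closed and has size at most $\kappa_r$.*

(b) *$\mathbb P(u)$ is isomorphic to each of its cones.*

(c) *There are posets $L_i$ $(i<r)$ such that $L_i$ is $\kappa_i^+$-closed, $|L_i|\le\kappa_{i+1}$, and $\prod_{i<r}L_i\rhd\mathbb P(u)$.*

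(d) *For each $i<r$, $\mathbb P(u)$ adds a surjection from $(\kappa_i^+)^V$ onto $\kappa_{i+1}$.*

(e) *If $r\ge1$, then $\mathbb P(u)\rhd\mathrm{Col}(\kappa_0^+,\kappa_1)$.*

*Proof.* The case $r=0$ is trivial. Let $u=s^\frown t$, where $s$ and $t$ have length $m$. We first check (a)–(e) for $\Phi=\mathbb P(s)*\dot{\mathbb Q}(s,t)$.

By induction, $\mathbb P(s)$ forces that $\mathbb Q(s,t)$ is $\kappa_{m-1}^+$-directed closed, has size at most $\kappa_r$, and is isomorphic to each of its cones. Properties (a), (d) and (e) for $\Phi$ follow directly from the definition and the induction hypothesis.

For (b), we use (4) in the last step of
$$\Phi\restriction(p,\tau)\cong(\mathbb P(s)\restriction p)*(\dot{\mathbb Q}(s,t)\restriction\tau)\cong(\mathbb P(s)\restriction p)*\dot{\mathbb Q}(s,t)\cong\Phi.$$

For (c), take $L_i$ $(i<m-1)$ for $\mathbb P(s)$. Take $\mathbb P(s)$-names $\dot L_i$ $(m\le i<r)$ for the corresponding posets for $\mathbb P(t)$. Let $\dot L_{m-1}$ name $\mathrm{Col}(\kappa_{m-1}^+,\kappa_m)$. By (T2), (T3) and (T5),
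$$\prod_{i<m-1}L_i\times\prod_{m-1\le i<r}T(\mathbb P(s),\dot L_i)\ \rhd\ \Phi.$$
By (T1) the factors have the required closure and size.

We now pass to $\mathbb P(u)=\mathbb T_{\kappa_0}\Phi$. Properties (d) and (e) hold because $\mathbb P(u)\rhd\Phi$. Properties (a)–(c) hold for $\Phi$ in every $V^B$ with $B\in V_{\kappa_0}$. They pass to $T(B,\dot\Phi)$ by (T1)–(T3); for (b), note that $T(B,\dot\Phi)\restriction\tau\cong T(B,\dot\Phi\restriction\tau)$. Finally, they pass to a product of $\kappa_0$ such posets; for (c), group the factors according to $i$. ∎

## 5. Master conditions

Fix a block $s^\frown t$ with $s,t$ of equal length. Write $\rho=\min s$ and $\nu=\max s$. Consider the definable posets
$$S=T(\mathbb P(s),\dot{\mathbb Q}(s,t)),\qquad \mathbb A=\mathbb T_\rho\mathbb P(s),\qquad \mathbb S=\mathbb T_\rho S.$$
By (T1), $\mathbb S$ is $\nu^+$-closed. By Lemma 3.3(c),
$$\mathbb A\cong\mathbb P(s). \tag{5}$$
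(If $s$ has length $1$, both sides are trivial.)

For $a\in\mathbb A$ and $\sigma,\sigma'\in\mathbb S$, write $\sigma'\le_a\sigma$ if for every $i=(B,\xi)\in I_\rho$,
$$\Vdash_B\ \text{“}\,a(i)\Vdash_{\mathbb P(s)}\sigma'(i)\le\sigma(i)\,\text{”}.$$
A name for a pair is equivalent to a pair of names. So $\mathbb P(s^\frown t)$ is the set $\mathbb A\times\mathbb S$ with the preorder
$$(a',\sigma')\le(a,\sigma)\iff a'\le a\ \text{ and }\ \sigma'\le_{a'}\sigma. \tag{6}$$
The relation $\le_1$ is the order of $\mathbb S$. If $a'\le a$, then $\le_a$ is contained in $\le_{a'}$. Moreover,
$$\sigma'\le_a\sigma\ \Longrightarrow\ \text{there is }\sigma''\le\sigma\text{ with }(a,\sigma'')\text{ equivalent to }(a,\sigma'). \tag{7}$$
To see (7), work in $V^B$ and let $\sigma''(i)$ be the term that equals $\sigma'(i)$ if $a(i)$ is in the generic filter, and equals $\sigma(i)$ otherwise.

For the rest of this section, **$s$ has length at least $2$ and $Z=Z(\pi,b)$ is an $(s,t)$-hull**. By Lemma 2.1, $Z\prec H_t$, $V_\rho\subseteq Z$, and $Z$ is closed under $\rho$-sequences. The posets above belong to $Z$, since they are definable in $H_t$ from $s$ and $t$.

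**Lemma 5.1.** *For every $\tau\in S\cap Z$ there are an open map $e:\mathbb P(s)\to S\cap Z$ and a term $m\in S$ such that $e(1)\le\tau$ and*
$$p\Vdash_{\mathbb P(s)}m\le e(p)\quad\text{for every }p\in\mathbb P(s).$$

*Proof.* By (T2), $S\cong S_0\times S_1$, where
$$S_0=T\big(\mathbb P(s),\dot{\mathrm{Col}}(\nu^+,\min t)\big),\qquad S_1=T\big(\mathbb P(s),\dot{\mathbb P}(t)\big).$$
The isomorphism belongs to $Z$, so $S\cap Z\cong(S_0\cap Z)\times(S_1\cap Z)$. We show that $\mathbb P(s)$ projects onto each factor.

*The first factor.* The poset $S_0$ is $\rho^+$-closed and has size at most $\min t$. By Lemma 2.1(c),(d), $S_0\cap Z$ is $\rho^+$-closed and has size at most $2^\rho$. Let $\kappa_1>2^\rho$ be the second entry of $s$. Lemmas 4.1(e) and 3.2 give
$$\mathbb P(s)\rhd\mathrm{Col}(\rho^+,\kappa_1)\rhd S_0\cap Z.$$

*The second factor.* The definable poset $\mathbb P(t)$ has the form $\mathbb T_{\min t}\Phi$, and $|\mathbb P(s)|<\min t$. By Lemma 3.3(b) there is a projection $\mathbb P(t)\to S_1$. Choose one in $Z$. By elementarity it restricts to a projection $\mathbb P(t)\cap Z\to S_1\cap Z$.

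By definability, $\pi(\mathbb P(s))=\mathbb P(t)$. So by Lemma 2.1(b), the map $F\mapsto\pi(F)(b)$ sends the product $\mathbb P(s)^{V_\rho}$ onto $\mathbb P(t)\cap Z$. It preserves the order and $1$.

This map is also open. Suppose $\pi(F')(b)\le\pi(F)(b)$. Let $F''(x)=F'(x)$ if $F'(x)\le F(x)$, and let $F''(x)=F(x)$ otherwise. Then $F''\le F$ and $\pi(F'')(b)=\pi(F')(b)$. Using Lemma 3.3(a), we get
$$\mathbb P(s)\cong\mathbb P(s)^{V_\rho}\rhd\mathbb P(t)\cap Z\rhd S_1\cap Z.$$

*The map $e$.* Lemma 3.3(a) also gives $\mathbb P(s)\cong\mathbb P(s)\times\mathbb P(s)$. Hence there is a projection $e_0:\mathbb P(s)\to S\cap Z$. Choose $p_0$ with $e_0(p_0)\le\tau$. Let $e$ be $e_0$ composed with an isomorphism $\mathbb P(s)\to\mathbb P(s)\restriction p_0$, which exists by Lemma 4.1(b).

*The term $m$.* If $G$ is $\mathbb P(s)$-generic, then $\{e(p)^G:p\in G\}$ belongs to $V[G]$. It is a directed subset of $\mathbb Q(s,t)^{V[G]}$ of size less than $\nu^+$, so it has a lower bound. Let $m$ be a name for such a bound. ∎

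We now apply this lemma in every small extension simultaneously.

**Proposition 5.2.** *For every $\sigma_0\in\mathbb S\cap Z$ there is $m\le\sigma_0$ in $\mathbb S$ such that, for every dense $D\subseteq\mathbb S$ with $D\in Z$, the set*
$$\{a\in\mathbb A:\ m\le_a\sigma\text{ for some }\sigma\in D\cap Z\}$$
*is dense in $\mathbb A$.*

*Proof.* **Step 1: hulls persist in small extensions.** Let $B\in V_\rho$ be a poset and let $g$ be $B$-generic. Put $Z[g]=\{\dot x^g:\dot x\in Z\text{ is a }B\text{-name}\}$. We claim that $Z[g]$ is an $(s,t)$-hull in $V[g]$.

The map $\pi$ lifts to $\hat\pi:H_s[g]\to H_t[g]$, and these structures are the $H_s$ and $H_t$ of $V[g]$. For a function $F\in H_s$ from $V_\rho$ to $B$-names, let $F^g(x)=F(x)^g$. Then $\hat\pi(F^g)(b)=(\pi(F)(b))^g$.

Every $B$-name in $Z$ has the form $\pi(F)(b)$ for such an $F$. Every function in $H_s[g]$ with domain $V_\rho[g]$ agrees on $V_\rho$ with some $F^g$, and $b\in\hat\pi(V_\rho)$. Hence $Z[g]=Z(\hat\pi,b)$, which proves the claim.

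**Step 2: the condition.** Let $i=(B,\xi)\in I_\rho$. Since $i\in Z$, we have $\sigma_0(i)\in Z$. Apply Lemma 5.1 in $V^B$ to the hull $Z[\dot g]$ and the term $\sigma_0(i)$. Let $\dot e_i$ and $m(i)$ be $B$-names for the resulting map and term. This defines $m\in\mathbb S$.

For $a\in\mathbb A$, define $e(a)\in\mathbb S$ by letting $e(a)(i)$ be a name for $\dot e_i(a(i))$. Then $e$ is order-preserving, $e(1)\le\sigma_0$, and
$$m\le_a e(a)\quad\text{for all }a\in\mathbb A. \tag{8}$$
Taking $a=1$ gives $m\le\sigma_0$.

**Step 3: $e(a)\in Z$ for every $a$.** For $i=(B,\xi)$, it is forced that $e(a)(i)\in Z[\dot g]$. So there are a maximal antichain $M_i\subseteq B$ and names $\tau_{i,r}\in Z$, for $r\in M_i$, with $r\Vdash e(a)(i)=\tau_{i,r}$.

The array $\langle\tau_{i,r}:i\in I_\rho,\ r\in M_i\rangle$ is a subset of $Z$ of size $\rho$, so it belongs to $Z$. The condition $e(a)$ is defined from this array by mixing. Hence $e(a)\in Z$.

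**Step 4: density.** Let $D\in Z$ be dense in $\mathbb S$, and let $a\in\mathbb A$. By Step 3 and elementarity, there is $\sigma\in D\cap Z$ with $\sigma\le e(a)$.

For each $i$, it is forced that $\sigma(i)\in \dot S\cap Z[\dot g]$, that $\sigma(i)\le\dot e_i(a(i))$, and that $\dot e_i$ is open. By the maximum principle, choose $a'(i)\le a(i)$ such that $\dot e_i(a'(i))\le\sigma(i)$ is forced. Then $a'\le a$ and $e(a')\le\sigma$. By (8), $m\le_{a'}\sigma$. ∎

## 6. The final model

Return to the blocks $s_n,t_n$ of Proposition 2.2 and to the notation $\rho,\nu_n,\lambda,X_n$ of §2. Let $\rho=\kappa_0<\kappa_1<\cdots$ enumerate the entries of the blocks. Let $\mathbb A_n$ and $\mathbb S_n$ be the posets of §5 for the pair $(s_n,t_n)$. Thus $\mathbb S_n$ is $\nu_n^+$-closed.

Using (5), fix an identification of $\mathbb A_n$ with $\mathbb P(s_n)$ for each $n$. By (6), $\mathbb P(s_{n+1})$ is then a preorder on $\mathbb P(s_n)\times\mathbb S_n$. Inductively, $\mathbb P(s_n)$ is represented by a preorder on $\prod_{l<n}\mathbb S_l$. Call this preorder $\mathbb P_n$. It belongs to $H_{s_n}$ and has at most $\nu_n$ equivalence classes.

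Let $\mathbb P_\omega$ be the set $\prod_{n<\omega}\mathbb S_n$ with the preorder
$$q\le p\iff q\restriction n\le p\restriction n\text{ in }\mathbb P_n\text{ for every }n.$$

**Lemma 6.1.** *The restriction map $\mathbb P_\omega\to\mathbb P_n$ is a projection. So are the identity maps*
$$\mathbb P_n\times\prod_{l\ge n}\mathbb S_l\to\mathbb P_\omega\qquad\text{and}\qquad\mathbb P_n\times\mathbb S_n\to\mathbb P_{n+1},$$
*where the domains carry the product order.*

*Proof.* All these maps preserve $1$, and they preserve the order by (6). If $a\le p\restriction n$, then $a^\frown(p\restriction[n,\omega))\le p$. So the restriction map is open.

Suppose $q\le p$ in $\mathbb P_\omega$. Put $r\restriction n=q\restriction n$. For $l\ge n$, use (7) to choose $r(l)\le p(l)$ with $(q\restriction l,r(l))$ equivalent to $(q\restriction l,q(l))$. By induction on $l$, $r\restriction l$ is equivalent to $q\restriction l$. So $r$ is equivalent to $q$ in $\mathbb P_\omega$, and $r$ is below $p$ in the product order. The last map is handled in the same way. ∎

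Let $G$ be $\mathbb P_\omega$-generic, and let $G_n$ be the induced $\mathbb P_n$-generic filter. Below, $\kappa_i^+$ always means $(\kappa_i^+)^V$.

**Lemma 6.2.** *$V[G]$ has no new $\rho$-sequences of ordinals. Its cardinals in the interval $(\rho,\lambda)$ are exactly the $\kappa_i^+$, and GCH holds at each of them. In particular, $\lambda=\rho^{+\omega}$ is a strong limit cardinal in $V[G]$.*

*Proof.* By Lemmas 6.1 and 3.1, every $\nu_n$-sequence of ordinals in $V[G]$ lies in $V[G_n]$. The case $n=0$ is the first assertion. For the rest, it suffices to check the assertions about a given $\kappa_i^+$ in $V[G_n]$ for large $n$.

By Lemma 4.1(d), $|\kappa_{l+1}|\le\kappa_l^+$ in $V[G_n]$ for all $l<2^n-1$. By Lemma 4.1(c), $V[G_n]$ is contained in an extension $V'$ of $V$ by $\prod_{l<2^n-1}L_l$.

For each such $l$, this product splits into a factor of size at most $\kappa_l$ and a $\kappa_l^+$-closed factor. By Lemma 3.1, all $\kappa_l$-sequences of ordinals in $V'$ are added by the first factor. So in $V'$, the ordinal $\kappa_l^+$ is a cardinal, and the power set of $\kappa_l$ injects into $\kappa_{l+1}$.

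Hence $V'$ and $V[G_n]$ have the same cardinals in this range, namely the $\kappa_l^+$. Taking $l=i+1$ gives $2^{\kappa_i^+}\le|\kappa_{i+2}|=\kappa_{i+1}^+$ in $V'$. Since the cardinals agree, the same bound holds in the inner model $V[G_n]$. ∎

**Theorem 6.3.** *$\mathbb P_\omega$ forces $\mathrm{Row}(\lambda,\rho^+,\rho^+)$.*

*Proof.* By Lemma 6.2, the sets $X_n$ are the same in $V$ and in the extension. Let $p\in\mathbb P_\omega$, let $\mu<\lambda$, and let $\dot f$ be a name for a function $\bigcup_nX_n\to\mu$. We find $q\le p$ forcing that $\dot f$ takes at most $\rho^+$ values on a suitable set $A$.

Fix $N\ge1$ with $\mu\le\nu_N$. For $n\ge N$, an *$n$-name* is a $\mathbb P_n$-name in $H_{s_n}$ that is forced to be a function $X_n\to\mu$. Every $\mathbb P_n$-name for such a function is equivalent to an $n$-name.

**Step 1: reduce the name.** For $n=N,N+1,\dots$ in turn, apply Lemma 3.1 to $\mathbb P_{n+1}\times\prod_{l>n}\mathbb S_l$ and the name $\dot f\restriction X_{n+1}$. At stage $n$ we strengthen only the coordinates $p(l)$ with $l>n$, so each coordinate changes finitely often. By Lemma 6.1, we may therefore assume that there are $(n+1)$-names $\dot f_n$ with
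$$p\Vdash\dot f\restriction X_{n+1}=\dot f_n\qquad(n\ge N).$$

**Step 2: choose the hulls and the condition.** By Proposition 2.2, choose hulls $Z_n$ satisfying (1) such that, for $n\ge N$,
$$\dot f_n,\ p(n),\ \mu,\ \mathbb P_n,\ \mathbb P_{n+1}\in Z_n.$$
For $n\ge N$, let $q(n)\le p(n)$ be the element of $\mathbb S_n$ given by Proposition 5.2 for $Z_n$ and $\sigma_0=p(n)$. For $n<N$, let $q(n)=p(n)$. Then $q\le p$.

Put $A_n=Z_n\cap[\nu_n,\nu_{n+1})$ and $A=\bigcup_{n\ge N}A_n$. As noted in §2, $A$ has order type $\lambda$.

**Step 3: verify the gluing condition.** Let $G$ be generic with $q\in G$, and let $f=\dot f^G$. For $n\ge N$ define
$$\mathcal F_n=\{\dot h^{G_n}:\dot h\in Z_n\text{ is an }n\text{-name}\}.$$
We check (3). Let $h\in\mathcal F_{n+1}\cup\{f\restriction X_{n+1}\}$ and $c\in[A_n]^{\le\rho}$.

The function $h$ has an $(n+1)$-name in $Z_n$. This name is either $\dot f_n$ or an element of $Z_{n+1}\cap H_{s_{n+1}}\subseteq Z_n$. Also $c\in V$ by Lemma 6.2, so $c\in Z_n$ by Lemma 2.1(d). Hence $Z_n$ contains a $\mathbb P_{n+1}$-name $\dot h_c$ for the function $h_c:X_n\to\mu$. Let
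$$D=\{\sigma\in\mathbb S_n:\ (1,\sigma)\Vdash_{\mathbb P_{n+1}}\dot h_c=\dot h'\text{ for some }n\text{-name }\dot h'\}.$$
Then $D\in Z_n$. Since $\mathbb P_n$ and $X_n$ have size at most $\nu_n$, Lemmas 3.1 and 6.1 show that $D$ is dense in $\mathbb S_n$.

By Proposition 5.2 and the genericity of $G_n$, there are $a\in G_n$ and $\sigma\in D\cap Z_n$ with $q(n)\le_a\sigma$. Choose $r\in G$ with $r\le q$ and $r\restriction n\le a$. Then
$$r(n)\le_{r\restriction n}q(n)\le_{r\restriction n}\sigma.$$
So $r\restriction(n+1)\le(1,\sigma)$, and therefore $(1,\sigma)\in G_{n+1}$.

Since $\sigma\in Z_n$, elementarity gives an $n$-name $\dot h'\in Z_n$ witnessing $\sigma\in D$. Thus $h_c=(\dot h')^{G_n}\in\mathcal F_n$. This proves (3).

**Step 4: count.** In $V$ we have $|Z_N\cap H_{s_N}|\le2^\rho<\kappa_1$. So $|\mathcal F_N|\le\rho^+$ in $V[G]$. By Lemma 2.3, $f$ takes at most $\rho^+$ values on the bounded subsets of $A$ of size $\le\rho$. ∎

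*Proof of Theorem B.* Over $V[G]$, force with $C=\mathrm{Col}(\chi,\rho^+)$. This poset is $\chi$-closed and has size $\rho^+$. In the extension $|\rho^+|=\chi$, all larger cardinals are preserved, and $\lambda=\chi^{+\omega}$. Counting nice names and using Lemma 6.2 shows that GCH holds on $[\chi,\lambda)$.

Work in $V[G]$. Let $\dot f$ be a $C$-name for a function $[\lambda]^{<\chi}_{\rm bd}\to\mu$, where $\mu<\lambda$. The forcing $C$ does not change this domain. For $x\in[\lambda]^{<\chi}_{\rm bd}$ put
$$F(x)=\{(r,\alpha)\in C\times\mu: r\Vdash\dot f(x)=\alpha\}.$$
Since $\lambda$ is a strong limit, $F$ takes fewer than $\lambda$ values. By Theorem 6.3 there is $A\in[\lambda]^\lambda$ such that $F$ takes at most $\rho^+$ values on $[A]^{<\chi}_{\rm bd}$.

Each $F(x)$ is a partial function on $C$, so it has size at most $\rho^+$. Hence all possible values of $\dot f$ on $[A]^{<\chi}_{\rm bd}$ lie in a single set of size at most $\rho^+$. After forcing with $C$, this set has size at most $\chi$. ∎

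*Proof of Theorem A.* Theorem B with $\chi=\omega$ makes $\aleph_\omega$ Rowbottom. With $\chi=\omega_1$ it gives $\mathrm{Row}(\aleph_\omega,\omega_1,\omega_1)$, so $\aleph_\omega$ is Magidor. In the second case the final collapse also forces CH. So in both cases GCH holds below $\aleph_\omega$.

Finally, force GCH at and above $\aleph_\omega$ by the usual $\aleph_{\omega+1}$-closed reverse Easton iteration. The colorings in question have domains of size $\aleph_\omega$. The iteration therefore adds no new colorings, and both partition properties persist. ∎

I do not claim that the large cardinal hypothesis is optimal. The exact consistency strengths of "$\aleph_\omega$ is Jónsson" and of "there is a Magidor cardinal" remain open.

## References

[A] A. W. Apter, *On a problem of Silver*, Fund. Math. 116 (1983), 33–38.

[AK] A. W. Apter and P. Koepke, *The consistency strength of $\aleph_\omega$ and $\aleph_{\omega_1}$ being Rowbottom cardinals without the axiom of choice*, Arch. Math. Logic 45 (2006).

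[BG] O. Ben-Neria and S. Garti, *Jónsson and Magidor filters*, arXiv:2503.13744.

[C] J. Cummings, *Iterated forcing and elementary embeddings*, in: Handbook of Set Theory, Springer, 2010.

[E] M. Eskew, *On a strengthening of Jónssonness for $\aleph_\omega$*, arXiv:1910.05834.

[EH] P. Erdős and A. Hajnal, *On a problem of B. Jónsson*, Bull. Acad. Polon. Sci. 14 (1966).

[EsH] M. Eskew and Y. Hayut, *On the consistency of local and global versions of Chang's Conjecture*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1607.04904.

[F] M. Foreman, *Large cardinals and strong model theoretic transfer properties*, Trans. Amer. Math. Soc. 272 (1982).

[GH] S. Garti and Y. Hayut, *Magidor cardinals*, J. Math. Soc. Japan 70 (2018); arXiv:1508.04903.

[GHS] S. Garti, Y. Hayut and S. Shelah, *On the verge of inconsistency: Magidor cardinals and Magidor filters*, Israel J. Math. 220 (2017); arXiv:1601.07745.

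[H] Y. Hayut, *Magidor–Malitz reflection*, Arch. Math. Logic 56 (2017).

[Ka] A. Kanamori, *The Higher Infinite*, 2nd ed., Springer, 2003.

[Ko] P. Koepke, *Some applications of short core models*, Ann. Pure Appl. Logic 37 (1988).

[Ku] K. Kunen, *Saturated ideals*, J. Symbolic Logic 43 (1978).

[L] P. B. Larson, *The Stationary Tower: Notes on a Course by W. Hugh Woodin*, Amer. Math. Soc., 2004.

[M] M. Magidor, *On the role of supercompact and extendible cardinals in logic*, Israel J. Math. 10 (1971).

[P] K. Prikry, *Changing measurable into accessible cardinals*, Dissertationes Math. 68 (1970).
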